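\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,latexsym,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}{Definition}
\newenvironment{proof}
      {\medskip\noindent{\bf Proof:}\hspace{1mm}}
      {\hfill$\Box$\medskip}
\def\qed{\hfill$\Box$\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\one}{\mathbf{1}}

\title{Cycle packing in digraphs and regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bienia and Meyniel, Dean, and Bollob\'as and Scott conjectured that the edges of every Eulerian digraph on $n$ vertices can be partitioned into $O(n)$ directed cycles. We prove this conjecture, which contains the recently settled Erd\H{o}s--Gallai conjecture as a special case. We also obtain the asymptotically sharp constant for undirected graphs whose degrees are large and within a bounded ratio of one another: such a graph can be partitioned into a forest and $(\frac12+o(1))n$ cycles. In particular, Haj\'os' conjecture holds asymptotically for $d$-regular graphs as $d\to\infty$, however large $n$ is compared with $d$.
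\end{abstract}

\section{Introduction}

The problem of decomposing a graph, that is, partitioning its edges, into few cycles has been studied since the 1960s. Call a graph \emph{Eulerian} if all its degrees are even. Erd\H{o}s and Gallai (see~\cite{EGP}) conjectured that $O(n)$ cycles and edges suffice to decompose any graph on $n$ vertices or, equivalently, that $O(n)$ cycles suffice when the graph is Eulerian. The easy bound $O(n\log n)$ was lowered to $O(n\log\log n)$ by Conlon, Fox and Sudakov~\cite{CFS} and to $O(n\log^* n)$ by Buci\'c and Montgomery~\cite{BM}. The conjecture was proved in 2026 by OpenAI~\cite{O} and by Kim~\cite{K}.

Two stronger conjectures have remained open. The first concerns digraphs, which we take to have no loops or parallel edges, although opposite edges are allowed. A digraph is \emph{Eulerian} if the in-degree of each vertex equals its out-degree. We do not require connectivity.

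\begin{conjecture}[Bienia--Meyniel~\cite{BiM}, Dean~\cite{D}, Bollob\'as--Scott~\cite{BS}]\label{conj:BS}
Every Eulerian digraph on $n$ vertices can be decomposed into $O(n)$ directed cycles.
\end{conjecture}

Every Eulerian graph has an Eulerian orientation, so this implies the Erd\H{o}s--Gallai conjecture. The best previous bound, due to Knierim, Larcher, Martinsson and Noever~\cite{KLMN}, is $O(n\log\Delta)$, where $\Delta$ is the maximum degree. Very recently, Bai and Wu~\cite{BW} proved the fractional relaxation. Our main result is the conjecture itself.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every Eulerian digraph on $n$ vertices can be decomposed into at most $Cn$ directed cycles.
\end{theorem}

The second conjecture predicts the best constant in the undirected problem.

\begin{conjecture}[Haj\'os, see~\cite{L}]\label{conj:H}
Every Eulerian graph on $n$ vertices can be decomposed into at most $\frac{n-1}{2}$ cycles.
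\end{conjecture}

Gir\~ao, Granet, K\"uhn and Osthus~\cite{GGKO} proved this asymptotically for graphs of linear minimum degree. We extend their result to all graphs whose degrees are comparable and exceed a constant.

\begin{theorem}\label{thm:regular}
For all $\epsilon>0$ and $K\geq 1$ there is $d_0$ such that every graph $G$ on $n$ vertices with $\delta(G)\geq d_0$ and $\Delta(G)\leq K\delta(G)$ can be decomposed into a forest and at most $(\frac12+\epsilon)n$ cycles.
\end{theorem}

If $G$ is Eulerian, the forest is necessarily empty, and disjoint unions of odd cliques show that $\frac12$ is best possible. In general we get at most $(\frac32+\epsilon)n$ cycles and edges. The graphs $K_{2k+1,m}$ with $m\gg k\gg 1$ show that $\frac32$ cannot be lowered when $K$ is large.

To prove Theorem~\ref{thm:main}, we delete random cycles, each drawn from an optimal fractional decomposition of the current graph. Every edge then disappears at the same rate, while codegrees fall faster than degrees. Our key lemma strengthens the fractional bound for graphs with small codegrees, by enough to make the total cost linear. The proof does not use the results of~\cite{BW,K,O}, but it owes something to earlier work. Averaging over insertions into and deletions from a random ordering comes from the recent proof of the Erd\H{o}s--S\'os conjecture (see~\cite{RS}). It was adapted to Eulerian digraphs by Mubayi and Verstra\"ete~\cite{MV} and to weights by Bai and Wu~\cite{BW}. Charging cycles to a summable function of the degrees appears in~\cite{K}. For Theorem~\ref{thm:regular}, we use the theorem of~\cite{GGKO} and, as in~\cite{CFS}, set aside a random subgraph.

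Section~\ref{sec:digraphs} deduces Theorem~\ref{thm:main} from the key lemma, which is proved in Section~\ref{sec:key}. Theorem~\ref{thm:regular} is proved in Section~\ref{sec:regular}. Paths and cycles in digraphs are always directed, and the degree of a vertex in an Eulerian digraph means its out-degree. Logarithms are natural and $x^+=\max(x,0)$. In Sections~\ref{sec:digraphs} and~\ref{sec:key}, all implied constants are absolute.

\section{Eulerian digraphs}\label{sec:digraphs}

A \emph{fractional decomposition} of an Eulerian digraph $G$ gives each cycle $C$ a weight $x_C\geq 0$ so that the cycles through any edge have total weight one. Let $\tau(G)$ be the least possible value of $\sum_C x_C$. For a function $I:V\times V\to[0,\infty)$, write $I(v,Y)=\sum_{y\in Y}I(v,y)$. We call $I$ \emph{admissible} if $I(v,v)=0$ and $I(v,V)\leq 1$ for all $v$. Our key lemma is the following.

\begin{lemma}\label{lem:key}
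There is an absolute constant $C_0$ such that, for every Eulerian digraph $G$ on a vertex set $V$, there are an admissible function $I$ and a pseudometric $\rho$ on $V$ with
\begin{equation}\label{eq:smooth}
|I(v,Y)-I(z,Y)|\leq C_0\,\rho(v,z)^{3/4}|Y|^{1/2}
\end{equation}
for all $v,z\in V$ and $Y\subseteq V$, and
\begin{equation}\label{eq:cost}
\tau(G)+\sum_{xy\in E(G)}\rho(x,y)\leq C_0\sum_{v\in V}\left(\sqrt{I(v,N^+(v))}+\sqrt{I(v,N^-(v))}\right).
\end{equation}
\end{lemma}

This already gives $\tau(G)=O(n)$. It also says that $\rho$ is small on a typical edge, so that \eqref{eq:smooth} lets us replace the first argument of $I(v,N^+(v))$ by a random vertex near $v$. When codegrees are small, this makes the right-hand side of \eqref{eq:cost} much smaller than $n$.

Now fix an Eulerian digraph $G$ on $n$ vertices, and an optimal fractional decomposition $x^H$ of each Eulerian subgraph $H$. The \emph{deletion process} is the continuous-time Markov chain $(G_t)_{t\geq 0}$ which starts at $G$ and, when in state $H$, deletes the edges of each cycle $C$ at rate $x^H_C$. It ends at the empty graph, so the deleted cycles decompose $G$. The expected number of cycles deleted between times $a$ and $b$ is $\int_a^b\E\tau(G_t)\,dt$. We write $p=e^{-t}$ throughout, and $d_t(v)$ and $N_t^+(v)$ for degrees and out-neighborhoods in $G_t$. Although edges are not deleted independently, the process has the following two properties.

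\begin{lemma}\label{lem:process}
\begin{itemize}
\item[(i)] The edges of $G$ with a given tail lie in $G_t$ independently, each with probability $p$. The same holds for the edges with a given head.
\item[(ii)] Let $A$ be a set of $c_0$ common in-neighbors of two distinct vertices $z$ and $u$, and let $c_t$ be the number of $v\in A$ with $vz,vu\in E(G_t)$. Then $\E e^{\lambda c_t}\leq(1+p^2(e^{2\lambda}-1))^{c_0/2}$ for all $\lambda\geq 0$.
\end{itemize}
\end{lemma}

\begin{proof}
Each surviving edge is deleted at rate one, and no cycle contains two edges with the same tail or the same head. This proves (i). For the same reason, deleting a cycle $C$ of the current graph lowers $c_s$ by some $j_C\in\{0,1,2\}$, and $\sum_Cx_Cj_C=2c_s$. Since $1-e^{-\theta j}\geq j(1-e^{-2\theta})/2$ for $0\leq j\leq 2$ and $\theta\geq 0$, the process $e^{\theta(s)c_s}$ is a supermartingale whenever $\theta\geq0$ and $\theta'=1-e^{-2\theta}$. Taking $e^{2\theta(s)}=1+e^{2(s-t)}(e^{2\lambda}-1)$ gives (ii).
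\end{proof}

For the rest of the section, fix $t$ and let $I$ and $\rho$ be given by Lemma~\ref{lem:key} for $G_t$. For $B\subseteq E(G)$, let $\rho(B)$ be the sum of $\rho(x,y)$ over all $xy\in B\cap E(G_t)$, and write $\rho(G)=\rho(E(G))$. Put
\[\kappa=\frac{1}{100C_0},\qquad \varphi(x)=\min(x,x^{-1/20}),\qquad \Lambda_t=\sum_{z:\,d_t(z)\geq 1}d_t(z)^{-1/120}.\]
If $d\geq 1$, $|Y|\leq 4d$ and $\pi$ is a probability distribution on $V$, then
\begin{equation}\label{eq:move}
\sqrt{I(v,Y)}\leq\Big(\sum_z\pi(z)I(z,Y)\Big)^{1/2}+\kappa d^{3/4}\sum_z\pi(z)\rho(v,z)+O(d^{-1/20}).
\end{equation}
Indeed, with $\bar\rho=\sum_z\pi(z)\rho(v,z)$, inequality \eqref{eq:smooth} and concavity bound the error by $O(\bar\rho^{3/8}d^{1/4})=O(d^{-1/32})(d^{3/4}\bar\rho)^{3/8}$, and \eqref{eq:move} follows from Young's inequality. We first apply this with $\pi$ uniform on a set of out-neighbors of $v$.

\begin{lemma}\label{lem:onestep}
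Let $A$ be a set of $k$ vertices and $B$ a set of edges of $G$ with tails in $A$, each vertex of $A$ being the tail of between $b$ and $2b$ of them. Put $d=pb$ and $Y_v=\{y:vy\in B\cap E(G_t)\}$. If $d<2$, then $\E\sum_{v\in A}\sqrt{I(v,Y_v)}=O(k\varphi(d))$. If $d\geq 2$ and $Z$ is a set of vertices, which may depend on $G_t$, then
\[\E\sum_{v\in A_Z}\sqrt{I(v,Y_v)}\leq 4\kappa\,\E\rho(B)+O\left(k\sqrt p+(k+\E|Z|)d^{-1/20}\right),\]
where $A_Z$ is the set of $v\in A$ such that at least half of $Y_v$ lies in $Z$.
\end{lemma}

\begin{proof}
Each term is at most one, and $Y_v$ is nonempty with probability at most $2d$. This gives the first claim, so let $d\geq 2$. By Lemma~\ref{lem:process}(i) and Chebyshev's inequality, the vertices with $|Y_v|\notin[d/2,4d]$ contribute $O(k/d)$ in expectation. For the other $v\in A_Z$, apply \eqref{eq:move} with $\pi_v$ uniform on $Y_v\cap Z$, a set of size at least $d/4$. The last two terms of \eqref{eq:move} sum to at most $4\kappa\rho(B)+O(kd^{-1/20})$. Let $c_t(z,u)$ be the number of $v\in A$ with $z,u\in Y_v$. As $I$ is admissible,
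\begin{equation}\label{eq:codeg}
\sum_v\sum_z\pi_v(z)I(z,Y_v)\leq\frac4d\sum_{z\in Z}\max_{u\neq z}c_t(z,u).
\end{equation}

Let $m_z$ be the number of edges of $B$ with head $z$ and put $\theta_z=3p^2m_z+\sqrt d$. For $u\neq z$, let $\mu=p^2c_0(z,u)\leq p^2m_z$. Every integer $c\geq0$ satisfies $(c-\theta_z)^+\leq 2^{1-\theta_z}(2^c-1)$, so Lemma~\ref{lem:process}(ii) with $\lambda=\log 2$ gives
\[\E(c_t(z,u)-\theta_z)^+\leq 2^{1-\theta_z}(e^{3\mu/2}-1)\leq 3\mu 2^{-\sqrt d}.\]
Since $\sum_{z\neq u}c_0(z,u)\leq 4b^2k$, these expectations sum to at most $12kd^22^{-\sqrt d}=O(k)$. Also $\sum_z3p^2m_z\leq 6pdk$. Thus \eqref{eq:codeg} has expectation $O(pk+k/d+d^{-1/2}\E|Z|)$. By the Cauchy--Schwarz inequality, the first terms of \eqref{eq:move} contribute $O(k\sqrt p+(k+\E|Z|)d^{-1/4})$ in expectation.
\end{proof}

The term involving $|Z|$ is harmless if the vertices of $Z$ have degree polynomial in $d$, or if $|Z|=O(k)$. The next lemma arranges the second situation for all edges outside a set with small in-degrees. For $j\geq0$, let $V_j$ be the set of vertices whose degree in $G$ lies in $[2^j,2^{j+1})$.

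\begin{lemma}\label{lem:peel}
There are a partition $E(G)=F\cup B_0\cup B_1\cup\cdots$ and disjoint vertex sets $U_0,U_1,\dots$ such that the following hold for all $j$.
\begin{itemize}
\item The edges of $B_j$ have their tails in $U_j$, and each vertex of $U_j$ is the tail of between $2^j$ and $2^{j+1}$ of them.
\item The edges of $B_j$ have at most $2|U_j|$ distinct heads.
\item Every vertex receives at most $2^{j+1}$ edges of $F$ from $V_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $F$ empty. At any moment, let $U_j$ be the set of vertices whose out-degree in $G-F$ lies in $[2^j,2^{j+1})$, and let $B_j$ be the set of edges of $G-F$ with tail in $U_j$. We take the values of $j$ in decreasing order. At stage $j$, while some vertex is the head of at least one but fewer than $2^j$ edges of $B_j$, move those edges to $F$. The sets $U_j$ and $B_j$ only shrink during this stage and do not change afterwards. At its end, each head of $B_j$ receives at least $2^j$ edges of $B_j$, which gives the second property. Each vertex receives fewer than $2^i$ new edges of $F$ at stage $i$, and an edge with tail in $V_j$ can only be moved at a stage $i\leq j$. This gives the third property.
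\end{proof}

Put $d_j=p2^j$ and $F_v=\{y:vy\in F\cap E(G_t)\}$. Call $v\in V_j$ \emph{steep} if $d_j\geq 2$ and more than half of the vertices $x\in N_t^+(v)$ have $d_t(x)>d_j^6$. For the edges of $F$ at steep vertices, we apply \eqref{eq:move} to a walk which continues for as long as the degrees rise quickly.

\begin{lemma}\label{lem:steep}
We have
\[\E\sum_{v\ \mathrm{steep}}\sqrt{I(v,F_v)}\leq 28\kappa\,\E\rho(G)+O\Big(\E\Lambda_t+\sum_j|V_j|\varphi(d_j)\Big).\]
\end{lemma}

\begin{proof}
Fix $j$ with $d=d_j\geq 2$. The number $n_u$ of $v\in V_j$ with $u\in F_v$ is binomial with mean at most $2d$, and $\sum_u\E n_u\leq 2d|V_j|$. Discard $v\in V_j$ if $d_t(v)\notin[d/2,4d]$ or if some $u\in F_v$ has $n_u>d^3$. The expected number of discarded vertices is at most $O(|V_j|/d)+\sum_u\E n_u^2/d^3=O(|V_j|/d)$.

Now regard $G_t$ as fixed. From each remaining steep vertex $v\in V_j$, step to a uniformly random out-neighbor of degree greater than $d^6$. Then move repeatedly to a uniformly random out-neighbor, stopping after the first such move $xz$ with $d_t(z)\leq d_t(x)^2$. Let $\pi_v$ be the distribution of the final vertex. The walk can only stop at $z$ by a move from a vertex of degree at least $\max(d^6,d_t(z)^{1/2})\geq d^4d_t(z)^{1/6}$. Until it stops, the degrees along it at least double. Hence $\pi_v(z)\leq 2d^{-4}d_t(z)^{-1/6}$ for non-isolated $z$. Each $u$ lies in at most $d^3$ of the remaining sets $F_v$, so
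\[\sum_v\sum_z\pi_v(z)I(z,F_v)\leq\sum_{z:\,d_t(z)\geq1}2d^{-1}d_t(z)^{-1/6}\leq 2\Lambda_t/d.\]
By the Cauchy--Schwarz inequality, the first terms of \eqref{eq:move} sum to at most $(|V_j|+\Lambda_t)d^{-1/2}$ over this class. The coefficients of $\Lambda_t$ form a geometric series in $j$.

It remains to bound the middle terms of \eqref{eq:move}, summed over all $j$. We have $d_j^{3/4}\leq 2d_t(v)^{3/4}$ for each remaining $v\in V_j$. By the triangle inequality, it therefore suffices to show that each edge $xy$ of $G_t$ satisfies
\[\sum_v2d_t(v)^{3/4}\,\Prob(\text{the walk from $v$ uses $xy$})\leq 28.\]
A walk which uses $xy$ first follows a path $v=x_0,\dots,x_k=x$, with $k\geq0$, along which $d_t(x_{i+1})>d_t(x_i)^2$. For the first step this holds because $d^6\geq(4d)^2$. The probability of following this path and then $xy$ is at most $2\prod_{i=0}^kd_t(x_i)^{-1}$. So the sum above is at most
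\[4\sum d_t(x_0)^{-1/4}\prod_{i=1}^kd_t(x_i)^{-1},\]
taken over all such paths. As $G_t$ is Eulerian, the product is the probability that a random walk from $x$ along reversed edges begins $x_k,\dots,x_0$. For any one outcome of that walk, the vertices which can play the role of $x_0$ have degrees that at least halve from each to the next. The expression is therefore at most $4\sum_{i\geq 0}2^{-i/4}\leq 28$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:main}:}
Write $N_j(v)=\{y:vy\in B_j\cap E(G_t)\}$. Since the square root is subadditive,
\[\sum_v\sqrt{I(v,N_t^+(v))}\leq\sum_{v\text{ not steep}}\sqrt{I(v,N_t^+(v))}+\sum_j\sum_{v\in U_j}\sqrt{I(v,N_j(v))}+\sum_{v\text{ steep}}\sqrt{I(v,F_v)}.\]
For the first sum, apply Lemma~\ref{lem:onestep} to the set of all edges leaving $V_j$, with $Z=Z_j=\{z:1\leq d_t(z)\leq d_j^6\}$. Summing a geometric series for each $z$ shows that $\sum_j|Z_j|d_j^{-1/20}=O(\Lambda_t)$. For the second sum, apply Lemma~\ref{lem:onestep} to $B_j$, with $Z$ its set of heads. For the third, apply Lemma~\ref{lem:steep}. We obtain
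\[\E\sum_v\sqrt{I(v,N_t^+(v))}\leq 36\kappa\,\E\rho(G)+O(\Phi_t),\quad\text{where}\quad\Phi_t=n\sqrt p+\E\Lambda_t+\sum_j(|V_j|+|U_j|)\varphi(d_j).\]
By Lemma~\ref{lem:process}(i), a vertex spends expected time at most $1/k$ at degree $k$. Hence $\int_0^\infty\E\Lambda_t\,dt\leq n\sum_kk^{-1-1/120}=O(n)$. Also $\int_0^\infty\varphi(d_j)\,dt\leq\int_0^\infty\varphi(x)\,dx/x=21$. Thus $\int_0^\infty\Phi_t\,dt=O(n)$.

The same argument with all edges reversed bounds the sum over in-neighborhoods. Since $72\kappa C_0<1$, the terms involving $\rho(G)$ are absorbed by the left-hand side of \eqref{eq:cost}. Therefore $\int_0^\infty\E\tau(G_t)\,dt=O(n)$, and some outcome of the process decomposes $G$ into $O(n)$ cycles.\qed

\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}

Let $G$ be an Eulerian digraph. By linear programming duality, there are real edge weights $w$, possibly negative, which sum to $\tau(G)$ and give every cycle weight at most one. Choose a \emph{root} in each component of $G$, noting that the components are strongly connected. We will build a potential on the vertices from heavy paths which can be spelled out in a sequence of random words.

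Let $\W=(W_1,\dots,W_j)$ be a sequence of finite words over the alphabet $V$. A \emph{route} to $v$ in $\W$ is a path $x_0\dots x_k$ from a root to $x_k=v$, together with an occurrence of $x_0\dots x_{k-1}$ as a subsequence of the concatenation $W_1\cdots W_j$. The route \emph{pays} for each word from which it takes a letter. By convention, a route with $k=0$ exists only if $j\geq 1$, and it pays for $W_j$. The \emph{score} of a route is the weight of its path minus the number of words it pays for. Let $f_v(\W)$ be the maximum of $e^{\text{score}}$ over all routes to $v$, or zero if there are none. The function $f_v$ is bounded, ignores the letter $v$, and does not decrease when letters or words are added.

We now describe the random words. A \emph{batch} is a set of $\nu$ independent uniform points of $[0,1]$, where $\Prob(\nu>k)=\binom{2k}{k}4^{-k}$ for $k\geq 0$. Then $\E z^\nu=1-\sqrt{1-z}$, so a batch meets a set $U$ of measure $|U|$ with probability $\sqrt{|U|}$. Also $\Prob(\nu\geq M)\geq 1/(2\sqrt M)$ for all real $M\geq 1$. To generate a \emph{random word} $W$, choose $q\in[\frac14,\frac12]$ and $s\in[0,1]$ uniformly and independently. Given $q$, make each vertex \emph{active} independently with probability $q$. Give each vertex $y$ an independent batch, of size $\nu_y$, whose points are called \emph{marks} of $y$ if $y$ is active. Let $W(\sigma)$ be the word obtained by reading the owners of the marks in $[0,\sigma]$ from left to right, and put $W=W(s)$.

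From now on, $\W=(\W',W)$ is a sequence of independent random words whose length is $j\geq 1$ with probability $2^{-j}$. Thus $\W'$ is empty with probability $\frac12$ and otherwise has the same law as $\W$. Put $m_v=\E f_v(\W)$. Comparing the laws of the lengths shows that, for further independent random words $W_1,\dots,W_j$,
\begin{equation}\label{eq:shift}
\E f_v(\W',W_1,\dots,W_j)\leq 2^{j-1}m_v.
\end{equation}

Let $xy$ be an edge. A route to $x$ which avoids $y$ can be extended along $xy$ if a further letter $x$ is available. A route to $x$ which passes through $y$ can be cut off at $y$, and the discarded part forms a cycle with $xy$, so has weight at most $1-w(xy)$. Hence $e^{w(xy)}f_x(\W)\leq ef_y(\W,W^*)$ whenever the word $W^*$ contains $x$. A random word does so with probability $\E[q\sqrt s]=\frac14$. Since $\E f_y(\W,W^*)\leq 2m_y$, we get
\begin{equation}\label{eq:crude}
e^{w(xy)}m_x\leq 8e\,m_y.
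\end{equation}
In particular, all $m_v$ are positive, as this is true at the roots.

Write $f_v=f_v(\W)$ and $X_v=f_v/m_v$. Let $f_v^{-y}=f_v(\W',W-y)$, where $W-y$ is $W$ with every letter $y$ removed. For an edge $xv$, append one letter $x$ to $W$, and let $g_{xv}$ be the maximum of $e^{\text{score}}$ over the routes to $v$ which use this new letter, or zero if there are none. Note that $g_{xv}$ does not depend on the marks of $x$ in $W$. Define
\[I(v,y)=\frac{\E[f_v-f_v^{-y}]}{m_v},\qquad J(v,x)=\frac{\E(g_{xv}-f_v)^+}{m_v},\qquad\rho(v,z)=\E|X_v-X_z|.\]
Our first lemma bounds the left-hand side of \eqref{eq:cost} in terms of these deletion and insertion effects.

\begin{lemma}\label{lem:edge}
We have $\tau(G)+\sum_{xy\in E(G)}\rho(x,y)=O\big(\sum_{xy\in E(G)}(I(x,y)+J(y,x))\big)$.
\end{lemma}

\begin{proof}
Fix an edge $xy$. Put $\omega=e^{w(xy)}$ and $\Gamma(\cdot)=(\omega f_x(\cdot)-f_y(\cdot))^+$. We claim that
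\[\omega f_x^{-y}\leq f_y+\Gamma(\W')+(g_{xy}-f_y)^+.\]
Take a best route to $x$ in $(\W',W-y)$, the claim being trivial if there is none. If it does not pay for the last word, then $\omega f_x^{-y}\leq\omega f_x(\W')\leq f_y+\Gamma(\W')$. If it pays for the last word and avoids $y$, extending it gives $\omega f_x^{-y}\leq g_{xy}$. Otherwise it pays for the last word and takes the letter $y$ from an earlier one. Cutting it off at $y$ then saves at least one payment, which makes up for the discarded cycle, so $\omega f_x^{-y}\leq f_y$. This proves the claim.

It follows that $\Gamma(\W)\leq\Gamma(\W')+\omega(f_x-f_x^{-y})+(g_{xy}-f_y)^+$. As $\Gamma$ vanishes on the empty sequence, $\E\Gamma(\W')=\frac12\E\Gamma(\W)$. Put $a_{xy}=\omega m_x/m_y$. Taking expectations and dividing by $m_y$ gives
\[\E(a_{xy}X_x-X_y)^+\leq\epsilon_{xy}:=2a_{xy}I(x,y)+2J(y,x).\]
Since $\E(a_{xy}X_x-X_y)=a_{xy}-1$, we have
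\[\rho(x,y)\leq\E|a_{xy}X_x-X_y|+|a_{xy}-1|\leq 2\E|a_{xy}X_x-X_y|\leq 4\epsilon_{xy}-2(a_{xy}-1).\]
As $G$ is Eulerian, $\sum_{xy}(a_{xy}-1)\geq\sum_{xy}\log a_{xy}=\sum_{xy}w(xy)=\tau(G)$. Summing over all edges and using $a_{xy}\leq 8e$, which is \eqref{eq:crude}, completes the proof.
\end{proof}

The law of a batch was chosen so that a bounded number of random words can imitate a denser one.

\begin{lemma}\label{lem:dense}
Let $W^*$ be generated independently of $\W'$ in the same way as $W(1)$, except that each vertex $y$ is active independently with some fixed probability $q_y\leq\frac34$. Then $\E f_v(\W',W^*)=O(m_v)$.
\end{lemma}

\begin{proof}
Divide $[0,1]$ into $k=128$ equal intervals $L_1,\dots,L_k$, in order, and take independent random words $W_1,\dots,W_k$. Map the marks of the $i$th word which lie in $[0,\frac12]$ onto $L_i$ by the increasing affine map, and let $W^{**}$ be the word read from all the images. With probability $2^{-k}$, independently of the marks, every $W_i$ has $s\geq\frac12$, and then $f_v(\W',W^{**})\leq e^kf_v(\W',W_1,\dots,W_k)$. So $\E f_v(\W',W^{**})=O(m_v)$ by \eqref{eq:shift}.

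Condition on $\W'$ and on the $k$ values of $q$. The sets of marks of different vertices in $W^{**}$ are now independent, and each misses a given set $U$ with probability at most
\[\prod_i\left(1-\tfrac14\sqrt{k|U\cap L_i|/2}\right)\leq e^{-2\sqrt{|U|}}\leq 1-\tfrac34\sqrt{|U|}.\]
Thus the marks of a vertex are at least as likely to meet $U$ in $W^{**}$ as in $W^*$. A route uses each vertex at most once. Hence, given the marks of all vertices other than $y$, the event $f_v>c$ either holds regardless of the marks of $y$, or holds exactly when they meet a certain finite union of intervals. Replacing the marks one vertex at a time gives $\E f_v(\W',W^*)\leq\E f_v(\W',W^{**})$.
\end{proof}

The next lemma uses this to control the deletion effects.

\begin{lemma}\label{lem:deletion}
We have $I(v,V)=O(1)$ and $|I(v,Y)-I(z,Y)|=O(\rho(v,z)^{3/4}|Y|^{1/2})$ for all $v$, $z$ and $Y$.
\end{lemma}

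\begin{proof}
Let $h(q)=\E[f_v\mid q]$. By Russo's formula, $qh'(q)=\sum_y\E[f_v-f_v^{-y}\mid q]$. Hence
\[m_vI(v,V)=4\int_{1/4}^{1/2}qh'(q)\,dq\leq 2h(\tfrac12)=O(m_v),\]
by Lemma~\ref{lem:dense}.

For nonempty $Y$, let $\xi=\sum_{y\in Y}(\one_{y\text{ active}}-q)/(1-q)$, so that $I(v,Y)=\E[X_v\xi]$ for every $v$. Let $\lambda=\pm 1/(8\sqrt{|Y|})$. By Hoeffding's lemma, $\E[e^{\lambda\xi}\mid q]\leq e^{\lambda^2|Y|/2}\leq 2$. Given $q$, the ratio $e^{\lambda\xi}/\E[e^{\lambda\xi}\mid q]$ is the density of a law under which the vertices are active independently, with probabilities at most $qe^{2|\lambda|}\leq\frac34$. Lemma~\ref{lem:dense} therefore gives $\E[X_ve^{\lambda\xi}]=O(1)$ for both signs of $\lambda$, whence $\E[X_v\xi^4]=O(|Y|^2)$. By H\"older's inequality,
\[|\E[(X_v-X_z)\xi]|\leq\rho(v,z)^{3/4}\big(\E[(X_v+X_z)\xi^4]\big)^{1/4}=O(\rho(v,z)^{3/4}|Y|^{1/2}),\]
as required.
\end{proof}

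Finally, we bound the insertion effects by the deletion effects. The idea is that a vertex with a large batch gains little from one more letter.

\begin{lemma}\label{lem:insertion}
For every $v$, we have $\sum_{x\in N^-(v)}J(v,x)=O\big(\sqrt{I(v,N^-(v))}\big)$.
\end{lemma}

\begin{proof}
Fix $c>0$. Let $T$ be the least $\sigma\in[0,1]$ with $f_v(\W',W(\sigma))>c$, taking $T=1$ if there is none. For $x\in N^-(v)$, define $T_x$ in the same way with $g_{xv}$ in place of $f_v$. The event $f_v\leq c<g_{xv}$ implies $T_x\leq s\leq T$, so its probability over the choice of $s$ is at most $(T-T_x)^+$.

Suppose that $x$ is active and condition on everything except the position $\beta$ of one of its marks. Let $T'\geq T$ be the value that $T$ takes when this mark is removed. Neither $T'$ nor $T_x$ depends on $\beta$. If $T_x<\beta<T'$, which has probability $(T'-T_x)^+\geq(T-T_x)^+$, then this mark can serve as the appended letter, so $T=\beta$ and $f_v(\W',W(1))>c$. Almost surely, at most one mark lies at $T$. Summing over all marks gives
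\[\sum_{x\in N^-(v)}\E\big[\one_{x\text{ active}}\,\nu_x(T-T_x)^+\big]\leq\Prob\big(f_v(\W',W(1))>c\big).\]
Integrating over $c$ and applying Lemma~\ref{lem:dense}, we obtain
\begin{equation}\label{eq:hazard}
\sum_{x\in N^-(v)}\E\big[\one_{x\text{ active}}\,\nu_x(g_{xv}-f_v)^+\big]=O(m_v).
\end{equation}

Let $M\geq 1$ and let $A_x$ be the event that $x$ is active and $\nu_x\geq M$. Given $q$, it has probability at least $1/(8\sqrt M)$ and is independent of the pair $(g_{xv},f_v^{-x})$. Therefore
\[m_vJ(v,x)\leq\E(g_{xv}-f_v^{-x})^+\leq 8\sqrt M\,\E\big[\one_{A_x}(g_{xv}-f_v^{-x})^+\big]\leq 8\sqrt M\Big(\E\big[\one_{A_x}(g_{xv}-f_v)^+\big]+m_vI(v,x)\Big).\]
By \eqref{eq:hazard}, it follows that $\sum_xJ(v,x)=O(M^{-1/2}+M^{1/2}I(v,N^-(v)))$. Since $I(v,V)=O(1)$, optimizing over $M$ gives the result.
\end{proof}

\noindent{\bf Proof of Lemma~\ref{lem:key}:}
By Lemma~\ref{lem:deletion}, dividing $I$ by an absolute constant makes it admissible, and \eqref{eq:smooth} holds. An admissible function satisfies $I(v,N^+(v))\leq\sqrt{I(v,N^+(v))}$, so \eqref{eq:cost} follows from Lemmas~\ref{lem:edge} and~\ref{lem:insertion}.\qed

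\section{Nearly regular graphs}\label{sec:regular}

In this section, we prove Theorem~\ref{thm:regular}. Almost all of the cycles are spent on dense, nearly isolated parts of the graph, where we use the following result.

\begin{theorem}[Gir\~ao, Granet, K\"uhn and Osthus~\cite{GGKO}]\label{thm:GGKO}
For all $\alpha,\epsilon>0$, every Eulerian graph on a sufficiently large number $N$ of vertices with minimum degree at least $\alpha N$ can be decomposed into at most $(\frac12+\epsilon)N$ cycles.
\end{theorem}

The deletion process will remove the rest with $o(n)$ cycles. To state the property that makes this possible, let $H$ be a graph on $V$, let $I$ be admissible and put
\begin{equation}\label{eq:levels}
\partial_HI=\sum_{xy\in E(H)}\sum_u|I(x,u)-I(y,u)|=\sum_u\int_0^\infty e_H(S_{u,\lambda},V\setminus S_{u,\lambda})\,d\lambda,
\end{equation}
where $S_{u,\lambda}=\{v:I(v,u)>\lambda\}$.

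\begin{definition}
A graph $H$ on $n$ vertices is $(\eta,\beta)$-spread if $\sum_vI(v,N_H(v))\leq\eta n+\beta\,\partial_HI$ for every admissible $I$.
\end{definition}

Deleting $m$ edges from such a graph leaves it $(\eta+2\beta m/n,\beta)$-spread. One way to verify the property is through codegrees.

\begin{lemma}\label{lem:codegree}
Let $R$ be a subgraph of $H$ with $|N_R(z)\cap N_H(u)|\leq c$ for all $z\neq u$, and let $A$ be a set of vertices of degree at least $r$ in $R$. Then $\sum_{v\in A}I(v,N_H(v))\leq cn/r+(2/r)\partial_HI$ for every admissible $I$.
\end{lemma}

\begin{proof}
For $v\in A$, average the inequality $I(v,N_H(v))\leq I(z,N_H(v))+\sum_u|I(v,u)-I(z,u)|$ over $z\in N_R(v)$. On summing over $v$, each $I(z,u)$ with $z\neq u$ has coefficient at most $c/r$.
\end{proof}

The next lemma says that a spread graph can be reduced to bounded average degree very cheaply. It is important that $\eta$ does not depend on $L$.

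\begin{lemma}\label{lem:spread}
For every $\epsilon>0$ there is $\eta>0$ such that for every $L\geq 1$ there is $d_1$ with the following property. Let $d\geq d_1$ and let $H$ be an $(\eta,L/d)$-spread Eulerian graph on $n$ vertices with maximum degree at most $Ld$, in which all but at most $n/\sqrt d$ vertices have degree at least $d$. Then the deletion process on any Eulerian orientation of $H$ deletes at most $\epsilon n$ cycles in expectation up to time $\log(d/d_1)$.
\end{lemma}

\begin{proof}
Let $H_t$ denote the process, and let $I$ and $\rho$ be given by Lemma~\ref{lem:key} for $H_t$. All but $n/\sqrt d$ vertices lie in the $O(\log 2L)$ classes $V_j$ with $d/4\leq 2^j\leq Ld$. Apply Lemma~\ref{lem:onestep} with $Z=V$ to the edges leaving each of these classes, and likewise to the edges entering it. By \eqref{eq:cost}, for $t\leq\log(d/d_1)$,
\[\E\tau(H_t)=O\left(n\sqrt p+n/\sqrt d+n\log(2L)(pd)^{-1/20}\right),\]
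with an absolute implied constant. So there is $T=T(\epsilon)$ such that, if $d_1$ is large, the times between $T$ and $\log(d/d_1)$ contribute at most $\epsilon n/2$. Choose $\eta$ with $4C_0T\sqrt\eta\leq\epsilon/2$. By \eqref{eq:cost} and the Cauchy--Schwarz inequality, it suffices to prove that
\begin{equation}\label{eq:early}
\E\sum_vI(v,N_H(v))\leq 4\eta n\qquad\text{for all }t\leq T.
\end{equation}
In the rest of the proof, asymptotic notation refers to $d\to\infty$ with $L$, $\eta$ and $T$ fixed. Put $M=L/\eta$.

We first show that the process roughly preserves the boundaries of small sets. Let $Q=A_t-pA_0$, where $A_t$ is the adjacency matrix of the digraph $H_t$. Let $X$ be the set of vertices $z$ such that $d_t(z)<pd_0(z)-d^{2/3}$, or $(Q^{\top}Q)(z,u)>3d^{2/3}$ for some $u\neq z$. If $z$ and $u$ have $c_0$ common in-neighbors at time zero, then $(Q^\top Q)(z,u)=c_t-p(a+a')+p^2c_0$, where $c_t$ is as in Lemma~\ref{lem:process}(ii) and each of $a,a'$ is binomial with parameters $c_0$ and $p$. Lemma~\ref{lem:process}(ii) and Hoeffding's lemma give $\Prob(c_t\geq p^2c_0+x)\leq e^{-x^2/c_0}$ for $x>0$, and Chernoff's inequality controls $a$, $a'$ and $d_t(z)$. Only $(Ld)^2$ vertices $u$ have $c_0>0$, so $\E|X|=o(n)$.

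Let $|S|\leq Md$ and $S'=S\setminus X$. Then $(\one_S^\top Q\one_{S'})^2\leq|S|\,\|Q\one_{S'}\|_2^2\leq|S|^2(Ld+3Md^{5/3})$. Both digraphs are Eulerian, so, counting edges in both directions,
\begin{equation}\label{eq:cuts}
p\,e_H(S,V\setminus S)-e_{H_t}(S,V\setminus S)=2\sum_{v\in S}(pd_0(v)-d_t(v))+2\,\one_S^\top Q\one_S\leq o(d)|S|+4Ld|S\cap X|.
\end{equation}

Next we truncate $I$. For each $u$, let $\lambda_u$ be the least number, not less than $1/(Md)$, such that at most $Md$ vertices $v$ have $I(v,u)>\lambda_u$. Put $I'(v,u)=(I(v,u)-\lambda_u)^+$. Then $I'$ is admissible and has at most $Md$ nonzero entries in each row and column. Since $\lambda_u\leq(1+\sum_vI(v,u))/(Md)$, passing from $I$ to $I'$ lowers $\sum_vI(v,N_H(v))$ by at most $Ld\sum_u\lambda_u\leq 2\eta n$.

Applying \eqref{eq:smooth} to two sets of size at most $2Md$, one for each sign, gives $\sum_u|I'(x,u)-I'(y,u)|=O(\rho(x,y)^{3/4}d^{1/2})$. By \eqref{eq:cost}, the values of $\rho$ on the $O(dn)$ edges of $H_t$ sum to $O(n)$. So H\"older's inequality gives $\partial_{H_t}I'=O(d^{3/4}n)$. Applying \eqref{eq:cuts} to the level sets of $I'$ in \eqref{eq:levels}, we find that
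\[p\,\partial_HI'\leq\partial_{H_t}I'+o(dn)+4Ld|X|.\]
Hence $\E\partial_HI'=o(dn)$. As $H$ is $(\eta,L/d)$-spread, the left-hand side of \eqref{eq:early} is at most $3\eta n+o(n)$.
\end{proof}

To apply Theorem~\ref{thm:GGKO}, we need to correct parities without leaving many edges at any vertex.

\begin{lemma}\label{lem:parity}
Let $J$ be a graph on $N$ vertices with minimum degree at least $\alpha N$ and let $m=\lceil 2/\alpha\rceil$. Then $J$ has a subgraph $F$ of maximum degree at most $m^2+1$ such that $J-F$ is Eulerian.
\end{lemma}

\begin{proof}
Among all $F$ with $J-F$ Eulerian, choose one minimizing $\sum_vd_F(v)^2$. It is a forest, so fewer than $2N/m^2$ vertices have $d_F\geq m^2$. Suppose that $d_F(v)\geq m^2+2$. By inclusion--exclusion, among any $m$ vertices some two have at least $2N/m^2$ common neighbors in $J$. So two neighbors $x,x'$ of $v$ in $F$ have a common neighbor $u$ in $J$ with $d_F(u)<m^2$. Taking the symmetric difference of $F$ with the cycle $vxux'$ lowers the sum of squares, a contradiction.
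\end{proof}

We can now remove the dense parts.

\begin{lemma}\label{lem:clusters}
For all $K\geq 1$ and $0<\epsilon,\eta<1$ there is $\gamma>0$ such that the following holds for all sufficiently large $d$. From any graph $G$ on $n$ vertices with all degrees in $[d,Kd]$, one can delete at most $(\frac12+\epsilon)n$ edge-disjoint cycles to leave an $(\eta,1/(\gamma d))$-spread graph $G'$ with minimum degree at least $\gamma d$.
\end{lemma}

\begin{proof}
Put $\theta=\eta/(100K)$ and $M=10K/\eta$, let $\zeta>0$ be sufficiently small in terms of $\theta$, $M$ and $\epsilon$, and put $\gamma=\zeta^2/2$. Start with $U=V$. While some $C\subseteq U$ has $|C|\leq Md$ and $e(C,U\setminus C)<\zeta^2d|C|$, remove $C$ from $U$. At most $\zeta^2dn$ edges join different parts of the resulting partition of $V$. Call a removed set $C$ \emph{closed} if $e(C,V\setminus C)\leq\zeta d|C|$. The other removed sets cover at most $2\zeta n$ vertices.

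Let $C$ be closed. Let $C'$ be the set of its vertices with fewer than $\theta^2d$ neighbors outside $C$, and let $Y$ be the set of vertices outside $C'$ with at least $\theta^2d$ neighbors in $C'$. Then $|C\setminus C'|\leq\zeta|C|/\theta^2\leq d/4$ and $|Y|\leq 2\zeta|C|/\theta^2\leq\epsilon|C|/3$. In particular, each vertex of $C'$ has at least $d/2$ neighbors in $C'$. Let $J_C$ be the graph on $C'\cup Y$ formed by those edges of $G[C'\cup Y]$ which meet $C'$. It has at most $2Md$ vertices and minimum degree at least $\theta^2d$. A vertex of $C'$ lies in no other such graph, so the graphs $J_C$ are edge-disjoint. They contain no edge of $G[U]$.

Choosing edges with probability $\theta$ and applying Chernoff's inequality, we find $R_C\subseteq J_C$ with the following properties:
\begin{itemize}
\item each vertex of $J_C$ has between a $\theta/2$ fraction and a half of its edges in $R_C$;
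\item $R_C[C']$ has minimum degree at least $\theta d/4$;
\item any two vertices have at most $2K\theta^2d$ common neighbors in $R_C$.
\end{itemize}
Apply Lemma~\ref{lem:parity} to $J_C-R_C$ to obtain a subgraph $F_C$ of bounded maximum degree. By Theorem~\ref{thm:GGKO}, the graph $J_C-R_C-F_C$ decomposes into at most $(\frac12+\frac\epsilon3)(1+\frac\epsilon3)|C|\leq(\frac12+\epsilon)|C|$ cycles. Delete these cycles for all closed $C$ to obtain $G'$. Its minimum degree is at least $\theta d/2\geq\gamma d$.

Let $I$ be admissible. We split $\sum_vI(v,N_{G'}(v))$ into three parts. First, let $R$ be the union of the graphs $R_C[C']$. If $z\in C'$ and $u\neq z$, then $|N_R(z)\cap N_{G'}(u)|\leq 3K\theta^2d$. Indeed, either $u$ has fewer than $\theta^2d$ neighbors in $C'$, or all its remaining edges to $C'$ lie in $R_C\cup F_C$. By Lemma~\ref{lem:codegree}, the vertices in the sets $C'$ contribute at most $12K\theta n+\frac{8}{\theta d}\partial_{G'}I$.

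Second, every vertex $u$ and every $S\subseteq U$ satisfy
\[|N_G(u)\cap S|\leq\frac KM|S|+\frac{e(S,U\setminus S)}{\zeta^2d},\]
the first term being sufficient if $|S|>Md$ and the second otherwise. Taking $S=S_{u,\lambda}\cap U$, integrating over $\lambda$ and summing over $u$ shows that the vertices of $U$ contribute at most $Kn/M+\partial_{G'}I/(\zeta^2d)$. Third, the remaining vertices number at most $(2\zeta+\zeta/\theta^2)n$. The total is at most $\eta n+\partial_{G'}I/(\gamma d)$.
\end{proof}

Lemma~\ref{lem:spread} stops at a graph of bounded average degree, which might still have many short cycles. We avoid this by holding back a subgraph of large girth and running the process a second time.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:regular}:}
We may assume that $\epsilon<1$. Let $\eta<1$ be given by Lemma~\ref{lem:spread} and let $\gamma<1$ be given by Lemma~\ref{lem:clusters} with $\eta/2$ in place of $\eta$. Put $L=9K/\gamma$ and let $d_1$ be given by Lemma~\ref{lem:spread}. Choose $r$, then $g$, and then $d_0$ sufficiently large, and put $d=\delta(G)$. By Lemma~\ref{lem:clusters}, we can delete at most $(\frac12+\epsilon)n$ cycles to leave an $(\eta/2,1/(\gamma d))$-spread graph $G'$ with all degrees in $[\gamma d,Kd]$.

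Sample the edges of $G'$ independently with probability $q=4r/(\gamma d)$. From the sample, delete all edges at vertices of degree greater than $8Kr/\gamma$, then an edge from each cycle of length at most $g$, and finally a forest, so as to leave an Eulerian graph $R$. The expected number of short cycles is at most $n\sum_{\ell\leq g}(Kd)^{\ell-1}q^\ell\leq n/2$. By Chernoff's inequality, the first step deletes at most $n/2$ edges in expectation, so at most $2n$ are deleted in expectation overall. Each vertex has degree less than $2r$ in the sample with probability at most $1/r$. Hence we can choose $R$ to have girth greater than $g$, maximum degree at most $8Kr/\gamma$, and at most $5n/r\leq n/\sqrt r$ vertices of degree less than $r$.

Remove a forest from $G'-R$ to leave an Eulerian graph $H$. This is the forest in our decomposition. Put $d'=\gamma d/2$. Since $d$ is large in terms of $r$, the graph $H$ is $(\eta,L/d')$-spread, has maximum degree at most $Ld'$, and has at most $4n/d'$ vertices of degree less than $d'$. By Lemma~\ref{lem:spread}, running the deletion process until time $\log(d'/d_1)$ costs at most $\epsilon n$ cycles in expectation. The out-degrees are then binomial with mean at most $Ld_1$. Delete further cycles through vertices of degree greater than $\sqrt r$ until there are no such vertices. This takes at most $r^{-1/2}$ times the sum of the squared degrees, so at most $\epsilon n$ cycles in expectation. Thus some choice of at most $2\epsilon n$ cycles reduces $H$ to an Eulerian graph $H'$ of maximum degree at most $\sqrt r$.

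The Eulerian graph $R\cup H'$ has maximum degree at most $Lr$. It is $(\eta,L/r)$-spread, by Lemma~\ref{lem:codegree} with $c=1+\sqrt r$ and $A$ the set of vertices of degree at least $r$ in $R$. Apply Lemma~\ref{lem:spread} again, with $r$ in place of $d$. In expectation, at most $\epsilon n$ cycles are deleted and at most $Ld_1n$ edges survive, of which at most $d_1n/\sqrt r\leq\epsilon n$ belong to $H'$. Decompose the surviving edges into cycles arbitrarily. Each cycle contains an edge of $H'$ or has length greater than $g$, so their expected number is at most $\epsilon n+Ld_1n/g\leq 2\epsilon n$. In total, some outcome uses at most $(\frac12+6\epsilon)n$ cycles. Replacing $\epsilon$ by $\epsilon/6$ completes the proof.\qed

\section{Concluding remarks}

Theorem~\ref{thm:main} also determines, up to an additive $O(n)$, the least number of paths needed to decompose an arbitrary digraph. At least $\sum_v(d^+(v)-d^-(v))^+$ paths are necessary. Deleting that many, each from a vertex of positive excess to one of negative excess, leaves an Eulerian digraph, and each of its $O(n)$ cycles splits into two paths.

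Our proof gives a very large constant in Theorem~\ref{thm:main}, while an example of Dean~\cite{D} shows that it must be at least $\frac43$. We also fall short of Conjecture~\ref{conj:H}. A bound of $(\frac12+o(1))n$ for all Eulerian graphs would imply that conjecture exactly, since one could glue many copies of a counterexample at a vertex. A more accessible goal may be to remove the hypothesis $\Delta(G)\leq K\delta(G)$ from Theorem~\ref{thm:regular}. Our argument uses it in two essential ways: it keeps the parts handled by Theorem~\ref{thm:GGKO} dense, and it makes almost all vertices reach bounded degree at about the same time.

\end{document}
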